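\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\title{Coulomb Dynamics of Magnetic Monopoles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\p}{\partial}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\lam}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\be}{\bar e}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Err}{\operatorname{Err}}

\begin{document}
\maketitle

\begin{abstract}
We consider the $SU(2)$ Yang-Mills-Higgs equations on Minkowski space,
with data describing slow, distant monopoles and antimonopoles of nearly
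least energy. For every value of the Higgs coupling, we prove that in the
limit of large separation the centres obey Newton's equations with Coulomb
forces, up to the first collision. At zero coupling the force between like
charges cancels and the force between opposite charges doubles, as Manton
predicted in 1977.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the motion of magnetic monopoles, the particle-like
solitons of the $SU(2)$ Yang-Mills-Higgs model (\cite{th,po}; see
\cite{jt,ms} for background). Identify $su(2)$ with $\R^3$, with inner
product $\lan\cdot,\cdot\ran$ and with the vector product as bracket
$[\cdot,\cdot]$. The fields are a gauge potential $A=(A_1,A_2,A_3)$ and a
Higgs field $\Phi$, with $A_i,\Phi:\R^3\to su(2)$. Put
\[
 D_i=\p_i+[A_i,\cdot],\quad F_{ij}=\p_iA_j-\p_jA_i+[A_i,A_j],\quad
 B_i=\tfrac12\epsilon_{ijk}F_{jk}.
\]
The static energy is $\E(A,\Phi):=\int_{\R^3}e$, where
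\[
 e:=\tfrac12|B|^2+\tfrac12|D\Phi|^2+V,\qquad
 V:=\tfrac{\lam}{4}(|\Phi|^2-1)^2,\qquad \lam\ge0 .
\]
For $\lam=0$ (the {\it BPS limit}) the condition $|\Phi|\to1$ at infinity
is retained. In the temporal gauge, with $E=\p_tA$ and $\Pi=\p_t\Phi$, the
evolution equations are
\begin{equation}\label{eq:ymh}
\begin{split}
 \p_tE_i&=-\epsilon_{ijk}D_jB_k-[\Phi,D_i\Phi],\\
 \p_t\Pi&=D_iD_i\Phi-\lam(|\Phi|^2-1)\Phi,
\end{split}
\end{equation}
together with the Gauss law $D_iE_i+[\Phi,\Pi]=0$.

Finite energy fields carry an integer {\it magnetic charge} $\int q$
(\cite{jt,gr}), where
\[
 q:=\tfrac1{4\pi}\lan B_i,D_i\Phi\ran=\tfrac1{4\pi}\dv\lan\Phi,B\ran .
\]
The {\it monopole mass} is the least energy in charge one:
\begin{equation}\label{eq:M}
 M:=\inf\Big\{\E(A,\Phi)\ \Big|\ \int q=1\Big\}.
\end{equation}
For $\lam=0$ one has $M=4\pi$, attained by the Prasad-Sommerfield
monopole (\cite{ps,bo}). Far from its core, a monopole has the magnetic
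field $x/|x|^3$ of a point charge. If $\lam=0$ the Higgs field is also of
long range: $|\Phi|\approx1-1/|x|$. Accordingly we set
\[
 \kappa:=1\ \text{ if }\lam=0,\qquad \kappa:=0\ \text{ if }\lam>0 .
\]

Take data describing $N$ monopoles, of charges $n_j=\pm1$, at mutual
distances of order $R\gg1$ and with speeds of order $R^{-1/2}$. Does the
solution still consist of $N$ particles after a time of order $R^{3/2}$,
when they have moved a distance comparable to $R$? If so, which forces
have acted on them? We prove that the particles persist, and that their
centres obey, to leading order,
\begin{equation}\label{eq:law}
 M\ddot z_j=4\pi\sum_{k\ne j}(n_jn_k-\kappa)\frac{z_j-z_k}{|z_j-z_k|^3}.
\end{equation}
For $\lam>0$ this is Coulomb's law. For $\lam=0$ it is the law found
formally by Manton \cite{m1}. The precise statements are
Theorems~\ref{thm:main} and~\ref{thm:data} in Section~\ref{sec:res}.

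The strategy comes from the work of Gustafson and Sigal \cite{gs} on
magnetic vortices. They control the fluctuation around a multi-soliton by
comparing two conserved energies, that of the field equation and that of
the effective dynamics, and they dispose of the worst remaining term by
recognizing it as a time derivative. We use both ideas. In \cite{gs} the
comparison rests on a spectral gap for the Hessian at a vortex, and on
exponentially weak interactions. Here the photon is massless, so there is
no gap and the interaction is of long range. We also wish to avoid any
non-degeneracy assumption when $\lam>0$. Our substitute is a
gauge-invariant coercivity estimate (Lemma~\ref{lem:coer}), which needs no
information on the shape of the cores. It is proved by comparing each core
with (\ref{eq:M}) across a sphere, and then averaging over the radius of
the sphere with a suitable power weight.

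Earlier work on the motion of monopoles may be arranged as follows.
\begin{center}
\begin{tabular}{|l|l|l|l|}\hline
 &$\lam=0$, like charges&$\lam=0$, mixed charges&$\lam>0$\\ \hline
Formal&Manton '77, '82&Manton '77&'t Hooft '74\\
 & &Goldberg et al.\ '78&(far field)\\ \hline
Rigorous&Stuart '94&---&---\\ \hline
\end{tabular}
\end{center}
The formal results are in N.~Manton (\cite{m1,m2}), J.~Goldberg, P.~Jang,
S.~Park and K.~Wali (\cite{gjpw}), and G.~'t~Hooft (\cite{th}). The
closest rigorous result is that of D.~Stuart (\cite{st}), who justified
the geodesic approximation on the moduli space of static solutions. It
concerns $\lam=0$ and charges of one sign, where the force in
(\ref{eq:law}) vanishes. On the static side, C.~Taubes (\cite{ta}) used
the attraction of a monopole-antimonopole pair to construct a saddle
point of $\E$. We know of no earlier derivation of (\ref{eq:law}) from
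(\ref{eq:ymh}) in any case where the force is non-zero.

Coulomb dynamics on the same time scale was derived by M.~Kunze and
H.~Spohn (\cite{ks}) for rigid charges coupled to the Maxwell field.
E.~Long and D.~Stuart (\cite{ls}) obtained the Lorentz force on a single
Klein-Gordon-Maxwell soliton. Our way of passing to the limit in the local
conservation laws, with errors bounded by an energy excess, follows
J.~Colliander and R.~Jerrard (\cite{cj}), R.~Jerrard (\cite{je}) and
F.-H.~Lin (\cite{li}) on vortices without gauge field. For recent results
on vortex dynamics and stability, see \cite{djm,lppss}.

Section~\ref{sec:pre} fixes the setting and states the theorems.
Section~\ref{sec:proofs} derives them from four lemmas, which are proved
in Section~\ref{sec:key} and the appendices.

\bigskip\noindent{\bf Notation.}
$\cB(z,\rho)$ and $\cS(z,\rho)$ are the ball and the sphere of centre $z$
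and radius $\rho$, and $\nu$ is the outward normal of the ball. We fix a
smooth radial function $0\le\chi\le1$, equal to $1$ on $\cB(0,1)$ and
supported in $\cB(0,2)$. Constants $C$ may depend on $N$, $\lam$ and the
limiting trajectory, but not on $R$. The symbol $o(1)$ refers to
$R\to\infty$.

\section{Yang-Mills-Higgs preliminaries and results}\label{sec:pre}

\subsection{Yang-Mills-Higgs equations}

A {\it configuration} is a smooth pair $u=(A,\Phi)$ of finite energy with
$s:=1-|\Phi|\in L^6$. The infimum (\ref{eq:M}) is taken over
configurations. Kato's inequality gives $|\nabla s|\le|D\Phi|$, and so
$\|s\|_6^2\le C\E(u)$. The map $\Phi\mapsto-\Phi$ preserves the energy and
reverses the charge. We have
\begin{equation}\label{eq:Mbound}
 4\pi|q|\le e,\qquad 4\pi\le M<12\pi ;
\end{equation}
the upper bound is checked in Appendix 2.

A {\it state} $w=(A,\Phi,E,\Pi)$ consists of a configuration and a smooth
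pair $(E,\Pi)\in L^2$ obeying the Gauss law. For $v\in\R^3$, the
covariant translation mode is
\[
 T_v:=-(v_kF_{ki},\,v_kD_k\Phi),\qquad |T_v|^2\le2e|v|^2 .
\]
The energy density $h$, momentum density $P$ and stress $\Theta$ are given
by
\begin{align*}
 h&:=e+\tfrac12(|E|^2+|\Pi|^2),\qquad P\cdot v:=\lan(E,\Pi),T_v\ran,\\
 \Theta_{ik}&:=\lan D_i\Phi,D_k\Phi\ran-\lan B_i,B_k\ran-\lan E_i,E_k\ran\\
 &\qquad+\delta_{ik}\big(\tfrac12(|E|^2+|B|^2+|\Pi|^2-|D\Phi|^2)-V\big).
\end{align*}
By a {\it solution} we mean a smooth solution of (\ref{eq:ymh}) whose
initial value is a state (for global existence see \cite{em,gk}).
Solutions satisfy
\begin{equation}\label{eq:cons}
 \p_th+\dv P=0,\qquad \p_tP_i+\p_k\Theta_{ik}=0 .
\end{equation}
As $|P|\le h$, integration over light cones shows that $\cH:=\int h$ is
conserved. As $|\p_ts|\le|\Pi|$, we have $s(t)-s(0)\in H^1$. Thus a
solution is a state at every time.

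\subsection{Multi-monopole configurations}

Fix charges $n_1,\dots,n_N\in\{\pm1\}$. For distinct points
$z=(z_1,\dots,z_N)$, the Coulomb fields are
\[
 U_z:=\sum_j\frac{n_j}{|x-z_j|},\qquad b_z:=-\nabla U_z,\qquad
 s_z:=\sum_j\frac{\kappa}{|x-z_j|}.
\]
The interaction energy and the reduced Hamiltonian are
\[
 W(y):=4\pi\sum_{j<k}\frac{n_jn_k-\kappa}{|y_j-y_k|},\qquad
 H(y,p):=\sum_j\frac{|p_j|^2}{2M}+W(y).
\]
Put $\delta(x):=\min_j|x-z_j|$ and $\Om_\rho:=\{\delta\ge\rho\}$. If the
separations are at least of order $R$, and $\rho\ll R$, Green's formula
and the mean value property give
\begin{equation}\label{eq:ext}
 \frac12\int_{\Om_\rho}(|b_z|^2+|\nabla s_z|^2)
 =\frac{2\pi N(1+\kappa)}{\rho}
 +4\pi\sum_{j<k}\frac{n_jn_k+\kappa}{|z_j-z_k|}+O(\rho^3R^{-4}).
\end{equation}
Given a unit $su(2)$-valued field $\phi$, we measure the deviation from
the Coulomb fields by
\begin{equation}\label{eq:g}
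 g:=\tfrac12|B-b_z\phi|^2+\tfrac12|D\Phi+(\nabla s_z)\phi|^2+V .
\end{equation}

We say that a family of states $w_R$ {\it represents} $(y,p)$, where the
$y_j$ are distinct, if for all $f\in C_c(\R^3)$, as $R\to\infty$,
\begin{equation}\label{eq:rep1}
 \int f(x/R)\,\big(h,\ q,\ R^{1/2}P\big)\,dx\ \to\
 \sum_jf(y_j)\,\big(M,\ n_j,\ p_j\big),
\end{equation}
and if
\begin{equation}\label{eq:rep2}
 \cH(w_R)\le NM+R^{-1}\big(H(y,p)+o(1)\big).
\end{equation}
These conditions are gauge-invariant, and they impose no uniform bound on
higher derivatives.

\subsection{Main results}\label{sec:res}

\begin{thm}\label{thm:main}
Let $\lam\ge0$ and $n_j=\pm1$. Let $(y,p)$ be a collision-free solution on
$[0,T]$ of
\begin{equation}\label{eq:ode}
 My_j'=p_j,\qquad p_j'=-\nabla_{y_j}W(y).
\end{equation}
Let $w_R(t)$ be solutions of (\ref{eq:ymh}) such that $w_R(0)$ represents
$(y(0),p(0))$. Then $w_R(R^{3/2}\tau)$ represents $(y(\tau),p(\tau))$,
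uniformly in $\tau\in[0,T]$.

Moreover, let $\delta_0>0$ and $z=Ry(\tau)$. For large $R$ there is a unit
field $\phi$ on $\Om_{\delta_0R}$ such that, at time $R^{3/2}\tau$ and
uniformly in $\tau$,
\begin{equation}\label{eq:far}
 \int_{\Om_{\delta_0R}}\big(g+|E|^2+|\Pi|^2\big)=o(1/R).
\end{equation}
\end{thm}

The hypothesis can be met at every point of the reduced phase space:

\begin{thm}\label{thm:data}
For all $\lam\ge0$, $n_j=\pm1$, distinct $y_j\in\R^3$ and $p_j\in\R^3$,
there is a family of states representing $(y,p)$.
\end{thm}

\begin{rem}
The Coulomb fields have energy of order $1/R$ in $\Om_{\delta_0R}$, so
(\ref{eq:far}) identifies the far field to leading order. The time $T$ is
arbitrary. For instance, a monopole-antimonopole pair follows a Kepler
ellipse for any given number of revolutions once $R$ is large.
\end{rem}

\begin{rem}
For $\lam>0$ our monopoles are near-minimizers of (\ref{eq:M}). One
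expects the minimizer to be the spherically symmetric solution of
\cite{th,po}. We neither prove nor use this. We give no rate of
convergence in Theorem~\ref{thm:main}, and we do not treat collisions.
\end{rem}

\section{Proofs}\label{sec:proofs}

Since $M<12\pi$, we need only consider configurations with
$\E\le12\pi N$, and we assume this bound from now on.

\subsection{Effective dynamics of monopoles}

Here we prove Theorem~\ref{thm:main}.

\subsubsection{Abelian projection}

Let $\phi$ be a smooth unit $su(2)$-valued field and $\zeta$ a real
function. For the potential $A^\zeta:=A-\zeta[\phi,D\phi]$, direct
computation gives $D^\zeta\phi=(1-\zeta)D\phi$ and
\begin{equation}\label{eq:curv}
\begin{split}
 F^\zeta_{ij}=F_{ij}&-\zeta\big(F_{ij}-\lan F_{ij},\phi\ran\phi\big)
 -(2\zeta-\zeta^2)[D_i\phi,D_j\phi]\\
 &-\p_i\zeta\,[\phi,D_j\phi]+\p_j\zeta\,[\phi,D_i\phi].
\end{split}
\end{equation}
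When $\zeta\equiv1$, $\phi$ is parallel and the magnetic field of
$A^\zeta$ is $b\phi$, where $b$ is 't~Hooft's field \cite{th}:
\begin{equation}\label{eq:b}
 b_i:=\lan B_i,\phi\ran-\tfrac12\epsilon_{ijk}\lan\phi,[D_j\phi,D_k\phi]\ran,
 \qquad |b-\lan B,\phi\ran|\le|D\phi|^2 .
\end{equation}
We have $\dv b=0$, and the flux of $b$ through a sphere is
$-4\pi\deg\phi$. We call this flux, divided by $4\pi$, the {\it charge} of
the sphere. A pair is {\it abelian} on a region if $\Phi=|\Phi|\phi\ne0$
and $D\phi=0$ there. In that case $B=b\phi$, and adding $\alpha\phi$ to
$A$, for a real one-form $\alpha$, adds $\curl\alpha$ to $b$.

The natural choice of $\phi$ is $\hat\Phi:=\Phi/|\Phi|$ (we put
$\hat\Phi=0$ where $\Phi=0$). However, small energy does not keep $\Phi$
away from zero, so we must regularize. Define
\[
 \be(y):=\int\exp(-|x-y|/2)\,e(x)\,dx,\qquad
 m(y):=\int\frac{e(x)\,dx}{(1+|x-y|)^{1/2}}\ \ge\ \be(y).
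\]

\begin{lem}[abelian projection]\label{lem:ab}
There is $\eta_0>0$ with the following property. For each configuration
there are a field $\xi$ with $\|\xi\|_2\le C$, and a smooth unit field
$\phi$ on the open $1$-neighbourhood of $G:=\{m\le\eta_0\}$, such that
\begin{equation}\label{eq:phi}
 |\hat\Phi-\phi|\le4|\xi|,\qquad |\Phi-\phi|\le|s|+4|\xi| .
\end{equation}
Moreover, with $k:=e+\be+|\xi|^2+(1+|\Phi|)(|D\phi|^2+|\xi|\sqrt e)$,
\begin{equation}\label{eq:k}
 \int_{\cB(y,1)}k\le C\be(y),\qquad
 \int_{\cB(y,1)}|D\phi|^4\le C\be(y)^2\qquad(y\in G).
\end{equation}
\end{lem}

The proof is in Appendix 1. Below, $b$ and $g$ are formed with this
$\phi$. Since $\be$ varies by a bounded factor on unit balls,
(\ref{eq:k}) can be summed over a covering of any subset of $G$.

\subsubsection{Centres and coercivity}

Fix $r>0$ and points $a_j$ with $|a_j-a_k|\ge20r$ for $j\neq k$. Put
\[
 \tilde\chi_j(x):=\chi\Big(\frac{x-Ra_j}{rR}\Big),\qquad
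 \chi_j(x):=\chi\Big(\frac{x-Ra_j}{4rR}\Big).
\]
A configuration is {\it localized} if
\begin{equation}\label{eq:loc}
 \int\Big(1-\sum_j\tilde\chi_j\Big)e\le\eta_1,\qquad
 \Big|\int\chi_jq-n_j\Big|\le\tfrac12\quad\text{for all }j .
\end{equation}
Here $\eta_1>0$ is a small constant, depending only on $N$ and $\lam$,
which is fixed in Section~\ref{sec:conc}. The {\it centre} $z_j$ is any
maximum point of $m$ in the closed ball $\cB(Ra_j,3rR)$. The sets
$\Om_\rho$ refer to these centres.

\begin{lem}[concentration]\label{lem:conc}
Let $R\to\infty$ along a sequence, and let $u_R$ be localized
configurations with $\limsup\E(u_R)\le NM$. Then:
\begin{enumerate}
\item $\lim_{L\to\infty}\limsup_{R\to\infty}\int_{\Om_L}e=0$.
\item $\int\chi_je\to M$, $\int\chi_jq\to n_j$, and
$\int\chi_j|T_v|^2\to M|v|^2$ for $v\in\R^3$.
\item Given $0<\eta\le\eta_0$, every sufficiently large $\rho_1$ has the
following property. For large $R$, $m\le\eta$ on $\Om_{\rho_1-2}$, and
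$\cS(z_j,\rho_1)$ has charge $n_j$.
\end{enumerate}
\end{lem}

\begin{lem}[coercivity]\label{lem:coer}
Under the same hypotheses, with $\rho_2:=R^{9/10}$,
\[
 \E(u_R)\ge NM+W(z)+\frac1{50}\int_{\Om_{\rho_2}}g-O(R^{-27/25}).
\]
\end{lem}

These lemmas are proved in Sections~\ref{sec:conc} and~\ref{sec:coer}.
They hold along arbitrary sequences. Hence, when they are applied to
$w_R(t)$, the resulting $o(1)$ errors are uniform in $t$.

\subsubsection{A priori bounds}

Let $20r$ be the least separation of the $y_j(\tau)$ on $[0,T]$ (any
$r>0$ if $N=1$), and let $a_j=y_j(0)$. Put $\tau=R^{-3/2}t$ and
$\Om:=\Om_{\rho_2}$. We first treat a short interval $[0,\tau_*]$.

Let $[0,\tau_R]$ be the largest subinterval of $[0,\tau_*]$ on which
(\ref{eq:loc}) holds with $h$ in place of $e$. The left sides of these
inequalities are continuous in time. They are $o(1)$ at $\tau=0$, by
(\ref{eq:rep1}) and (\ref{eq:rep2}). On $[0,\tau_R]$,
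Lemma~\ref{lem:coer} and the conservation of $\cH$ give
\begin{equation}\label{eq:ap1}
 \int(h-e)+\int_\Om g\le C/R .
\end{equation}
Since $e\le2g+C\delta^{-4}$ on $\Om$, and $|P|^2\le4e(h-e)$, it follows
that
\begin{equation}\label{eq:ap2}
\begin{gathered}
 \int_\Om h\le CR^{-9/10},\qquad \int_{\supp\nabla\chi_j}h\le C/R,\\
 \int|P|\le CR^{-1/2},\qquad \int_\Om|P|=o(R^{-1/2}).
\end{gathered}
\end{equation}
By (\ref{eq:cons}), $|\frac{d}{d\tau}\int\tilde\chi_jh|\le C$. Hence
$\int(1-\sum\tilde\chi_j)h\le o(1)+C\tau_*$. Also
$\int\chi_jq=n_j+o(1)$, by Lemma~\ref{lem:conc}. We can therefore fix
$\tau_*>0$, depending only on $N$, $\lam$, $r$ and $H(y(0),p(0))$, so that
$\tau_R=\tau_*$ for large $R$.

\subsubsection{Energy estimates}

Define the rescaled positions and momenta
\[
 Y_j:=a_j+\frac1M\int\chi_j\Big(\frac xR-a_j\Big)h\,dx,\qquad
 Q_j:=R^{1/2}\int\chi_jP\,dx .
\]
By Lemma~\ref{lem:conc} and (\ref{eq:ap1}), $Y_j=z_j/R+o(1)$. By
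(\ref{eq:cons}) and (\ref{eq:ap2}),
\begin{equation}\label{eq:YQ}
 MY_j'=Q_j+o(1),\qquad Q_j'=R^2\int\Theta\nabla\chi_j=O(1).
\end{equation}
In the definition of $Q_j$ we may integrate over $\cB(z_j,\rho_2)$ only,
at the cost of $o(1)$. So the Cauchy-Schwarz inequality and part 2 of
Lemma~\ref{lem:conc} yield
\[
 R\int_{\cB(z_j,\rho_2)}(h-e)\ge\frac{|Q_j|^2}{2M}-o(1).
\]
Add these bounds to Lemma~\ref{lem:coer}, and use $RW(z)=W(Y)+o(1)$,
(\ref{eq:rep2}) and the conservation of $\cH$. The result is
\begin{equation}\label{eq:control}
 R\int_\Om(g+h-e)\le50X_R+o(1),\qquad X_R:=H(y(0),p(0))-H(Y,Q).
\end{equation}
Thus the fluctuation is controlled by the loss of reduced energy.

\subsubsection{Effective dynamics}

Expand the stress on $\supp\nabla\chi_j$ about its Coulomb value
\[
 \Theta_z:=\nabla s_z\otimes\nabla s_z-b_z\otimes b_z
 +\tfrac12(|b_z|^2-|\nabla s_z|^2)I .
\]
The terms linear in the fluctuation are products of $b_z$ with
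$\lan B,\phi\ran-b_z$, and of $\nabla s_z$ with
$\lan D\Phi,\phi\ran+\nabla s_z$. The remainder is $O(g+h-e)$.

The tensor $\Theta_z$ is divergence-free away from the centres. So its
contribution can be computed on a small sphere about $z_j$. The
self-interaction integrates to zero by symmetry, and the cross terms give
\[
 \int\Theta_z\nabla\chi_j
 =4\pi\sum_{k\ne j}(n_jn_k-\kappa)\frac{z_j-z_k}{|z_j-z_k|^3}
 =-\nabla_{z_j}W(z).
\]

To handle the linear terms, introduce the rescaled fields
\[
 \omega_R(\tau,x):=\Big(R^2\lan\Phi,B\ran(Rx)-b_Y(x),\ \
 \kappa\big\{R^2\lan\Phi,D\Phi\ran(Rx)+\nabla s_Y(x)\big\}\Big).
\]
Let $K$ be a bounded set at a fixed positive distance from the $Y_j$. By
(\ref{eq:phi}) and H\"older's inequality,
$\|\Phi-\phi\|_{L^2(RK)}\le C_KR$. So by (\ref{eq:ap2}), replacing $\Phi$
by $\phi$ in the first slot of the two inner products changes $\omega_R$
by $O(R^{-9/20})$ in $L^1(K)$. Replacing $Y$ by $z/R$ changes it by $o(1)$
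uniformly on $K$. Together with (\ref{eq:ap1}), this shows that
\begin{equation}\label{eq:omega}
 \omega_R=O_{L^2(K)}(1)+o_{L^1(K)}(1),
\end{equation}
with an $L^2$ bound independent of $K$. It also shows, by
(\ref{eq:control}), that
\begin{equation}\label{eq:eff}
 Q_j'=-\nabla_jW(Y)+\int\Gamma_j(Y,x)\,\omega_R\,dx+O(|X_R|)+o(1).
\end{equation}
Here $\Gamma_j$ is a continuous matrix function, supported in
$4r\le|x-a_j|\le8r$.

\subsubsection{The linear term}

Estimating the integral in (\ref{eq:eff}) by (\ref{eq:control}) would give
$|X_R|^{1/2}$, which is too weak for Gronwall's inequality. We show
instead that the integral vanishes after averaging in time.

By (\ref{eq:YQ}), along a subsequence $(Y,Q)$ converges uniformly to a
Lipschitz path $(\bar Y,\bar Q)$. Let $\mathcal U$ be the complement, in
$(0,\tau_*)\times\R^3$, of the world lines of the $\bar Y_j$. By
(\ref{eq:omega}), along a further subsequence $\omega_R$ converges weakly,
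as a measure on $\mathcal U$, to some
$\omega\in L^2((0,\tau_*)\times\R^3)$.

Take the inner product of (\ref{eq:ymh}) with $\Phi$. Since
$\lan\Phi,[\Phi,D\Phi]\ran=0$, we obtain, with the Bianchi identity,
\begin{align*}
 \dv\lan\Phi,B\ran&=O(h),&
 \curl\lan\Phi,B\ran&=-\p_t\lan\Phi,E\ran+O(h),\\
 \curl\lan\Phi,D\Phi\ran&=0,&
 \dv\lan\Phi,D\Phi\ran&=\p_t\lan\Phi,\Pi\ran+O(h)\quad(\text{if }\lam=0).
\end{align*}
The Coulomb fields are divergence- and curl-free away from their poles. So
on compact subsets of $\mathcal U$, the divergence and curl of each
component of $\omega_R$ consist of terms of the forms
\[
 O\big(R^3h(Rx)\big),\qquad
 \p_\tau\big(R^{3/2}\lan\Phi,E\ran(Rx)\big),\qquad
 \p_\tau\big(R^{3/2}\lan\Phi,\Pi\ran(Rx)\big).
\]
The first is $O(1/R)$ in $L^1_{loc}(\mathcal U)$. The other two are
derivatives of functions which are $O(R^{-1/2})$ in $L^1_{loc}$. Indeed,
$\Phi(R\,\cdot)$ is bounded in $L^2_{loc}$, and
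$\|(E,\Pi)\|_2\le CR^{-1/2}$.

Hence both components of $\omega$ are divergence- and curl-free in
$\mathcal U$. This extends across the world lines, because the cutoffs
$\chi((x-\bar Y_j(\tau))/\varepsilon)$ tend to zero in $H^1(\R^3)$ as
$\varepsilon\to0$. A divergence- and curl-free field in $L^2(\R^3)$
vanishes. Therefore $\omega=0$.

\subsubsection{Conservation of the reduced energy, and iteration}

Put $X:=H(y(0),p(0))-H(\bar Y,\bar Q)$. By (\ref{eq:control}), $X\ge0$.
Integrate (\ref{eq:YQ}) and (\ref{eq:eff}) over any subinterval and let
$R\to\infty$. The linear term disappears; the endpoints cause no trouble,
since (\ref{eq:omega}) is uniform in $\tau$. Thus, almost everywhere,
\[
 M\bar Y_j'=\bar Q_j,\qquad |\bar Q_j'+\nabla_jW(\bar Y)|\le CX .
\]
It follows that
\[
 X'=-\frac1M\sum_j\bar Q_j\cdot\big(\bar Q_j'+\nabla_jW(\bar Y)\big)\le CX .
\]
By (\ref{eq:rep1}), $(\bar Y,\bar Q)(0)=(y,p)(0)$, so $X(0)=0$. Hence
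$X\equiv0$, and $(\bar Y,\bar Q)$ solves (\ref{eq:ode}). By uniqueness it
equals $(y,p)$, and no subsequences are needed.

Now (\ref{eq:rep1}) on $[0,\tau_*]$ follows from Lemma~\ref{lem:conc},
(\ref{eq:Mbound}), (\ref{eq:ap1}) and (\ref{eq:ap2}). The bound
(\ref{eq:rep2}) persists because $\cH$ and $H$ are conserved. Estimate
(\ref{eq:far}) follows from (\ref{eq:control}), since the centres are
$Ry_j(\tau)+o(R)$. In particular the hypothesis of the theorem holds again
at time $\tau_*$. The step $\tau_*$ is the same all along the trajectory,
so finitely many steps cover $[0,T]$. $\Box$

\subsection{Construction of initial data}

Here we prove Theorem~\ref{thm:data}. Put $\ell:=R^{19/20}$. The building
block is provided by the next lemma, proved in Section~\ref{sec:model}.

\begin{lem}[model monopole]\label{lem:model}
Let $\theta=1$ if $\lam>0$, and $\theta\in[\frac12,1]$ if $\lam=0$. For
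large $R$ there is a smooth pair of energy $M\theta+o(1/R)$, uniformly in
$\theta$, which outside $\cB(0,\ell)$ is abelian with $b=x/|x|^3$ and
$|\Phi|=\theta-\kappa/|x|$. No compactly supported change lowers its
energy by more than $o(1/R)$.
\end{lem}

{\it The configuration.} Let $z=Ry$. Let $b^j$ and $s^j$ be $b_z$ and
$s_z$ with the $j$-th term omitted. On $\cB(z_j,4\ell)$ write
$b^j=\curl\alpha^j$, with $|\alpha^j|\le C\ell R^{-2}$. With
$\zeta_j:=\chi((x-z_j)/2\ell)$, define on $\Om_\ell$
\[
 \tilde b:=b_z-\sum_j\curl(\zeta_j\alpha^j),\qquad
 \tilde s:=s_z-\sum_j\zeta_j\big(s^j-s^j(z_j)\big).
\]
There is an abelian pair on $\Om_\ell$ with $b=\tilde b$ and
$|\Phi|=1-\tilde s$. To obtain it, take a unit field $\phi$ of degree
$-n_j$ about $z_j$, and put $A=-[\phi,\nabla\phi]+\alpha\phi$. A suitable
$\alpha$ exists because the fluxes agree.

In $\cB(z_j,2\ell)$ place the model monopole with
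$\theta_j=1-s^j(z_j)$, centred at $z_j$ and with $\Phi$ replaced by
$n_j\Phi$. On the shell $\ell<|x-z_j|<2\ell$ the two pairs are abelian,
with the same $b$ and $|\Phi|$. The shell is simply connected, so they
differ by an $SO(3)$-valued gauge transformation. After shrinking the
shell, this extends over the ball, because $\pi_2(SO(3))=0$. So the pieces
glue to a configuration $u_R$.

The energy in $\cB(z_j,\ell)$ is $M\theta_j-2\pi(1+\kappa)/\ell+o(1/R)$.
The energy in $\Om_\ell$ is given by (\ref{eq:ext}), up to
$O(\ell R^{-2})$. Since
$M\sum_j(1-\theta_j)=8\pi\kappa\sum_{j<k}|z_j-z_k|^{-1}$, we obtain
\[
 \E(u_R)=NM+W(z)+o(1/R).
\]
Also $u_R$ is localized, with $a_j=y_j$, so Lemma~\ref{lem:conc} applies.

{\it The momenta.} Let $Z_j:=\chi((x-z_j)/\ell)\,p_j/M$ and
$Z:=\sum Z_j$. The Gauss law says that $(E,\Pi)$ is orthogonal in $L^2$ to
the gauge modes $\mathcal G\gamma:=(D\gamma,[\Phi,\gamma])$,
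$\gamma\in C_c^\infty$. Let $T^\sharp$ be the projection of $T_Z$ onto the
closure of the space of gauge modes. By the Kato and Sobolev inequalities,
$T^\sharp=\mathcal G\gamma$ for some $\gamma\in L^6$. This $\gamma$ solves
an elliptic equation with smooth coefficients, so it is smooth.

We claim that $\|T^\sharp\|_2=o(1)$. For $\gamma\in C_c^\infty$, replace
$A$ by $A+\varepsilon\gamma Z_j$. The components of $\gamma Z_j$ commute,
so the energy changes by exactly $\varepsilon L_1+\varepsilon^2L_2$, with
\[
 L_1=\int\lan T_{Z_j},\mathcal G\gamma\ran
 +\int\lan F_{ik},\gamma\ran\,\p_i(Z_j)_k,\qquad
 0\le L_2\le C\|\mathcal G\gamma\|_2^2 .
\]
For the bound on $L_2$ we used $\|\nabla Z_j\|_3\le C$ and
$\|\gamma\|_6\le C\|D\gamma\|_2$. The same two bounds show that the second
integral in $L_1$ is $O(\ell^{-1/2})\|\mathcal G\gamma\|_2$. The change
takes place inside the model monopole. So Lemma~\ref{lem:model} gives
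$\varepsilon L_1+\varepsilon^2L_2\ge-o(1)$ for all $\varepsilon$, that is,
$|L_1|\le o(1)\|\mathcal G\gamma\|_2$. The claim follows.

Set $(E,\Pi):=R^{-1/2}(T_Z-T^\sharp)$. The energy of $u_R$ in $\Om_\ell$
is $o(1)$. So part 2 of Lemma~\ref{lem:conc}, after polarization, gives
(\ref{eq:rep1}), and also
$R\int(h-e)\to\sum|p_j|^2/2M$. This proves (\ref{eq:rep2}). $\Box$

\section{Key properties}\label{sec:key}

\subsection{Energy of a core}

\begin{lem}\label{lem:core}
Let $\rho\ge4$ and $\{\rho-2\le|x-z_0|\le\rho\}\subset G$. Suppose
$\cS:=\cS(z_0,\rho)$ has charge $d=\pm1$. Put
\[
 \beta_0:=b-d\frac{x-z_0}{|x-z_0|^3},\quad
 \sigma_0:=s-\frac1{|x-z_0|},\quad
 J_0:=\frac12\int_\cS(|\beta_0|^2+\kappa|\nabla\sigma_0|^2),
\]
and let $\bar\sigma_0$ be the mean of $\sigma_0$ over $\cS$. For almost
every such $\rho$,
\begin{equation}\label{eq:core}
 \int_{\cB(z_0,\rho)}e+\frac{2\pi(1+\kappa)}\rho+4\pi\kappa\bar\sigma_0
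 +\frac34\rho J_0+C\int_\cS k\ \ge\ M .
\end{equation}
If $\lam>0$, the left side bounds the energy of a configuration $u'$ of
charge $d$, which equals $u$ on $\cB(z_0,\rho-2)$. Outside
$\cB(z_0,C\rho)$, $u'$ is abelian, with $|\Phi|=1$ and
$b=d(x-z_0)/|x-z_0|^3$.
\end{lem}

\noindent{\bf Proof:}
We may assume $z_0=0$ and $d=1$. The function $\beta_0\cdot\nu$ has mean
zero on $\cS$. We will use that the first non-zero eigenvalue of $-\Delta$
on the unit sphere is $2$.

Let $\lam=0$. By (\ref{eq:b}) and (\ref{eq:phi}),
$|\lan\Phi,B\ran-|\Phi|b|\le Ck$. Hence, by (\ref{eq:Mbound}),
\[
 \int_{\cB(0,\rho)}e\ge\int_\cS\lan\Phi,B\ran\cdot\nu
 \ge\int_\cS(1-s)\,b\cdot\nu-C\int_\cS k .
\]
The first integral on the right equals
\[
 4\pi-\frac{4\pi}\rho-4\pi\bar\sigma_0
 -\int_\cS(\sigma_0-\bar\sigma_0)\,\beta_0\cdot\nu .
\]
By Poincar\'e's inequality the last term is at most $\rho J_0/\sqrt2$ in
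modulus. As $M=4\pi$, this proves (\ref{eq:core}).

Let $\lam>0$. It suffices to construct $u'$. In the layer
$\rho-2\le|x|\le\rho-1$, keep $A$ and interpolate linearly from $\Phi$ to
$\phi$, using a smooth radial cutoff. In the layer $\rho-1\le|x|\le\rho$,
keep the Higgs field $\phi$ and use the potential $A^\zeta$, with $\zeta$
increasing smoothly from $0$ to $1$.

We have $s^2\le4V/\lam$. The interpolated Higgs field $\Phi'$ satisfies
$V(\Phi')\le C|\Phi-\phi|^2$ where $|\Phi|\le2$, and
$V(\Phi')\le V(\Phi)+C|\Phi-\phi|^2$ elsewhere. So by (\ref{eq:curv}),
(\ref{eq:phi}) and (\ref{eq:k}), the energy in the two layers is at most
\[
 C\int_{\rho-2\le|x|\le\rho}(k+|D\phi|^4)\le C\int_\cS\be\le C\int_\cS k .
\]

It remains to extend the pair outside $\cS$. On the unit sphere, choose a
one-form $\alpha$ with
\[
 *d\alpha=\rho^2(\beta_0\cdot\nu)(\rho\,\cdot),\qquad
 \|\alpha\|_2^2\le\tfrac12\|d\alpha\|_2^2 .
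\]
Then $\|d\alpha\|_2^2\le2\rho^2J_0$. Choose also a smooth function
$\gamma$ on $[1,\infty)$, of bounded support, with
\[
 \gamma(1)=1,\qquad
 \int_1^\infty\big(t^{-2}\gamma^2+\tfrac12\gamma'^2\big)\,dt\le\tfrac34 .
\]
This is possible since $\gamma=1/t$ gives the value $\frac12$. Extend the
abelian pair on $\cS$ by pulling it back under radial projection, and
extend $\alpha$ in the same way. Then add
$(\gamma(|x|/\rho)-1)\,\alpha\,\phi$ to the potential. The resulting field
$b$ is the sum of $x/|x|^3$ and the field of the two-form
$d(\gamma(|x|/\rho)\alpha)$. The latter has no flux through spheres, so
the two are orthogonal. The exterior energy is therefore
\[
 \frac{2\pi}\rho+\frac1{2\rho}\int_1^\infty
 \big(t^{-2}\gamma^2\|d\alpha\|_2^2+\gamma'^2\|\alpha\|_2^2\big)\,dt
 \le\frac{2\pi}\rho+\frac34\rho J_0 .
\]
The new pair has charge one. It is smooth off $\cS$, and its Higgs field
and the tangential part of its potential are continuous across $\cS$. By
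Appendix 2 we may smooth it near $\cS$, with an arbitrarily small change
of energy. $\Box$

\subsection{Concentration}\label{sec:conc}

\noindent{\bf Proof of Lemma~\ref{lem:conc}:}
We begin by relating the two notions of charge. Suppose the annulus
$\mathcal A=\{L\le|x-z_0|\le2L\}$, $L\ge1$, lies in $G$, and its spheres
have charge $d$. By (\ref{eq:b}) and (\ref{eq:phi}),
$|\lan\Phi,B\ran-b|\le C(k+|s||B|)$. Also $\int_{\mathcal A}k\le C$ and
$\|s\|_{L^2(\mathcal A)}\le CL$. Integration by parts then gives
\begin{equation}\label{eq:charge}
 \Big|\int\chi\Big(\frac{x-z_0}L\Big)q\,dx-d\Big|
 \le\frac CL+C\Big(\int_{\mathcal A}e\Big)^{1/2}.
\end{equation}
Fix $\eta_1<\eta_0/2$ with $C\eta_1^{1/2}\le\frac14$.

It suffices to prove parts 1 and 2 along a subsequence of any given
subsequence. Choose $L_0$ with $12\pi N(1+L_0)^{-1/2}\le\eta_0/2$. If
$y\notin G$, then $\cB(y,L_0)$ carries energy at least $\eta_0/2$. So, by
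(\ref{eq:loc}), $y$ lies within distance $L_0$ of some
$\supp\tilde\chi_j$. Moreover a $2L_0$-separated subset of
$\R^3\setminus G$ has a bounded number of points.

Pass to a subsequence, and merge points which stay at bounded distance. We
obtain a fixed $\rho_0$ and finitely many points $x_i\notin G$, with
mutual distances tending to infinity, such that
\[
 \R^3\setminus G\subset\bigcup_i\cB(x_i,\rho_0).
\]
We may assume that the limits
\[
 \mu_i:=\lim_{L\to\infty}\lim_{R\to\infty}\int_{\cB(x_i,L)}e\ \ge\ \eta_0/2
\]
exist. Clearly $\sum\mu_i\le NM$. By (\ref{eq:charge}), the charge $d_i$
of $\cS(x_i,\rho_0+1)$ is bounded, so we may take it to be constant.

In the iterated limit ($R\to\infty$, then $L\to\infty$), the energy in
$\{L/2\le|x-x_i|\le3L\}$ tends to zero. By (\ref{eq:charge}) and
(\ref{eq:Mbound}), $\mu_i\ge4\pi|d_i|$. We claim that $\mu_i\ge M$ if
$|d_i|=1$. For $\lam=0$ this has just been shown. For $\lam>0$, use
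(\ref{eq:k}) and averaging to choose $\rho\in[L,2L]$ such that
$\rho\int_{\cS(x_i,\rho)}(|b|^2+k)\to0$ in the iterated limit. The claim
then follows from (\ref{eq:core}).

Let $I_j$ be the set of $i$ with $x_i\in\cB(Ra_j,3rR)$. By
(\ref{eq:loc}) and (\ref{eq:charge}), $\cS(Ra_j,5rR)$ has charge $n_j$ for
large $R$. Since $\dv b=0$, we get $\sum_{I_j}d_i=n_j$. So some $d_i$ with
$i\in I_j$ is odd. For this $i$, either $|d_i|=1$ and $\mu_i\ge M$, or
$\mu_i\ge12\pi>M$. As $\sum\mu_i\le NM$, each $I_j$ consists of a single
index, with $d_i=n_j$ and $\mu_i=M$. The centre $z_j$ is not in $G$, so it
is within $\rho_0$ of this $x_i$. Part 1 and the first two limits in
part 2 follow.

For the last limit in part 2, let $|v|=1$. If $\lam=0$, then
\[
 \frac12\int\chi_j|B-n_jD\Phi|^2=\int\chi_j(e-4\pi n_jq)\to0 .
\]
When $B=\pm D\Phi$ we have $|T_v|^2=|B\times v|^2+|B\cdot v|^2=e$, and the
limit follows. If $\lam>0$, take the configuration $u'$ of
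Lemma~\ref{lem:core}, for the radius $\rho$ chosen above. In the iterated
limit $\E(u')\to M$, and the energy of $u'$ outside $\cB(x_i,L/2)$ tends
to zero. Put $I:=\frac12\int|T_v(u')|^2$. Pulling $u'$ back by a dilation
with factor $a$ in the direction $v$ preserves its charge. Hence
\[
 aI+a^{-1}(\E(u')-I)\ge M\qquad\text{for all }a>0 .
\]
That is, $4I(\E(u')-I)\ge M^2$. This forces $I\to M/2$, as required.

Finally, on $\Om_{\rho_1-2}$ we have
$m\le\int_{\Om_L}e+C(\rho_1-L-1)^{-1/2}$. So part 3 follows from part 1
and $\dv b=0$. $\Box$

\subsection{Inter-monopole interaction and coercivity}\label{sec:coer}

\noindent{\bf Proof of Lemma~\ref{lem:coer}:}
Take $\eta$ small and $\rho_1$ large, as in part 3 of
Lemma~\ref{lem:conc}; they are fixed below. Constants $C$ do not depend on
$\eta$ or $\rho_1$, while $C_1$ may depend on $\rho_1$.

For $\rho_1\le\rho\le\rho_2$, let $\beta_j,\sigma_j,\bar\sigma_j,J_j$ be
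the quantities of Lemma~\ref{lem:core} for the sphere
$\cS_j:=\cS(z_j,\rho)$. Put $J:=\sum J_j$ and
\[
 \Err(\rho):=\int_{\p\Om_\rho}(k+\rho|D\phi|^4)
 +\int_{\Om_\rho}\delta^{-2}k+\rho^3R^{-4}.
\]

{\it Step 1: the exterior energy.} Let $\beta:=b-b_z$ and
$\sigma:=s-s_z$. Almost everywhere, $\nabla s=-\lan D\Phi,\hat\Phi\ran$.
Expanding the squares in (\ref{eq:g}), and using (\ref{eq:b}) and
(\ref{eq:phi}), we find on $\Om_{\rho_1}$
\[
 e=g+\tfrac12(|b_z|^2+|\nabla s_z|^2)+b_z\cdot\beta
 +\nabla s_z\cdot\nabla\sigma+O(\delta^{-2}k).
\]
We integrate the two linear terms by parts. The boundary terms at infinity
vanish along a sequence of radii, because $\beta\in L^2$ and
$\sigma\in L^6$.

On $\cS_j$, $\beta$ has zero flux and $U_z$ is constant up to
$O(\rho R^{-2})$. Also $\beta=\beta_j+O(R^{-2})$ there. Hence
\[
 \int_{\Om_\rho}b_z\cdot\beta=\sum_j\int_{\cS_j}U_z\,\beta\cdot\nu
 =O(\rho^2R^{-2}J^{1/2}+\rho^3R^{-4}).
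\]
If $\kappa=1$, write $s^j=s_z-1/|x-z_j|$, so that $\sigma=\sigma_j-s^j$.
The function $s^j$ is harmonic in $\cB(z_j,\rho)$, and its gradient there
is $O(R^{-2})$. So the mean value property and Poincar\'e's inequality on
$\cS_j$ give
\begin{align*}
 \int_{\Om_\rho}\nabla s_z\cdot\nabla\sigma
 &=-\sum_j\int_{\cS_j}\sigma\,\p_\nu s_z\\
 &=4\pi\sum_j\big(\bar\sigma_j-s^j(z_j)\big)
 +O(\rho^2R^{-2}J^{1/2}+\rho^3R^{-4}).
\end{align*}
Combining these with (\ref{eq:ext}), we obtain
\begin{equation}\label{eq:outer}
 \int_{\Om_\rho}e\ge\int_{\Om_\rho}g+\frac{2\pi N(1+\kappa)}\rho+W(z)
 +4\pi\kappa\sum_j\bar\sigma_j-\frac{\rho J}{100}-C\Err .
\end{equation}

{\it Step 2: adding the cores.} On $\cS_j$, (\ref{eq:b}) and
(\ref{eq:phi}) give
\begin{align*}
 |\beta_j|&\le|B-b_z\phi|+|D\phi|^2+CR^{-2},\\
 |\nabla\sigma_j|&\le|D\Phi+(\nabla s_z)\phi|+C\rho^{-2}|\xi|+CR^{-2}
 \qquad(\text{if }\kappa=1).
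\end{align*}
Therefore
\begin{equation}\label{eq:J}
 \rho J\le\frac{21}{20}\,\rho\int_{\p\Om_\rho}g+C\Err .
\end{equation}
Add (\ref{eq:outer}) and the $N$ inequalities (\ref{eq:core}). The
self-energies and the terms $\bar\sigma_j$ cancel. Since
$\frac{76}{100}\cdot\frac{21}{20}<\frac45$, for almost every
$\rho\in[\rho_1,\rho_2]$ we have
\begin{equation}\label{eq:rho}
 \E-NM-W(z)\ge\int_{\Om_\rho}g-\frac45\,\rho\int_{\p\Om_\rho}g-C\Err(\rho).
\end{equation}

{\it Step 3: averaging over the radius.} Let
\[
 \psi(\rho):=\min\big\{1,\ (\max(\rho,\rho_1)/\rho_2)^{6/5}\big\}.
\]
We also write $\psi$ for the function $\psi(\delta(x))$. Then
$\psi(\rho_1)=C_1R^{-27/25}$, and $\rho\psi'=\frac65\psi$ on
$(\rho_1,\rho_2)$. Put $\mathcal D:=\int_{\Om_{\rho_1}}\psi g$. Multiply
(\ref{eq:rho}) by $\psi'$ and integrate. The left side of (\ref{eq:rho})
and $\int_{\Om_{\rho_1}}g$ are bounded, and
$1-\frac45\cdot\frac65=\frac1{25}$. So
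\begin{equation}\label{eq:avg}
 \E-NM-W(z)\ge\frac{\mathcal D}{25}-C\int\psi'\Err\,d\rho-C_1R^{-27/25}.
\end{equation}

{\it Step 4: the errors.} Let $\delta_1:=\max(\delta,\rho_1)$. For $f=\psi$
and $f=\psi/\delta_1$ we have $f(x)\le(1+|x-y|)^3f(y)$. Hence convolution
with $\exp(-|x|/2)$ is bounded on $L^1(f\,dx)$, uniformly in $\rho_1$ and
$R$. By (\ref{eq:k}),
\[
 \int\psi'\Err\,d\rho\le C\int_{\R^3}\frac{\psi e}{\delta_1}
 +C\int_{\Om_{\rho_1-1}}\psi\,\be^{\,2}+R^{-13/10}.
\]
We have $e\le e_1+e_2$, where $e_1:=2g$ and $e_2:=C\delta^{-4}$ on
$\Om_{\rho_1}$, while $e_1:=0$ and $e_2:=e$ elsewhere. Since
$\int_{\rho_1}^\infty\rho^{6/5-5}\rho^2\,d\rho\le C$, the first integral
is at most $2\mathcal D/\rho_1+C_1R^{-27/25}$.

For the second integral, let $\be_1$ and $\be_2$ be the convolutions of
$e_1$ and $e_2$ with $\exp(-|x|/2)$. From $\be\le\be_1+\be_2$ we get
$\be^{\,2}\le2\be\,\be_1+\be_2^{\,2}$. Here $\be\le\eta$ on
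$\Om_{\rho_1-1}$, and $\be_2\le C_1(1+\delta)^{-4}$. So the second
integral is at most $C\eta\mathcal D+C_1R^{-27/25}$. Altogether,
\begin{equation}\label{eq:err}
 \int\psi'\Err\,d\rho\le C(\eta+\rho_1^{-1})\mathcal D+C_1R^{-27/25}.
\end{equation}
Now fix $\eta$ small, and then $\rho_1$ large. Estimates (\ref{eq:avg})
and (\ref{eq:err}) give
\begin{equation}\label{eq:final}
 \E\ge NM+W(z)+\frac{\mathcal D}{50}-C_1R^{-27/25}.
\end{equation}
Since $\psi=1$ on $\Om_{\rho_2}$, the lemma follows. $\Box$

\subsection{The model monopole}\label{sec:model}

\noindent{\bf Proof of Lemma~\ref{lem:model}:}
For $\lam=0$, start from the solution of \cite{ps}:
\[
 A=-\Big(1-\frac{\theta|x|}{\sinh\theta|x|}\Big)[\phi,\nabla\phi],\quad
 \Phi=\Big(\theta\coth\theta|x|-\frac1{|x|}\Big)\phi,\quad
 \phi=-\frac x{|x|}.
\]
It satisfies $B=D\Phi$ and has energy $4\pi\theta$. Cut off its
exponentially small terms in $\ell/2\le|x|\le\ell$. Any compactly
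supported change of the result has energy at least
$4\pi\int q=4\pi\theta$.

For $\lam>0$, take a minimizing sequence for (\ref{eq:M}). Each of its
members is localized, with $N=1$ and $a_1=0$, for some large value of $R$.
By Lemma~\ref{lem:conc}, after translation its energy densities are tight.
So for each large $R$ we can choose a translated member $u_R$ which is
localized at this $R$ and has $\E(u_R)\le M+R^{-2}$.

By (\ref{eq:final}) with $N=1$, $\mathcal D=O(R^{-27/25})$. By
(\ref{eq:J}) and (\ref{eq:err}), there is $\rho\in[\rho_1,\rho_2]$ with
$\rho J+\Err(\rho)=O(R^{-27/25})$. For this $\rho$, by (\ref{eq:outer}),
the configuration $u'$ of Lemma~\ref{lem:core} satisfies
\[
 \E(u')\le\E(u_R)+O(R^{-27/25})=M+o(1/R).
\]
Since $C\rho_2<\ell$ for large $R$, a translate of $u'$ has the required
form. Compactly supported changes preserve the charge, so they have energy
at least $M$. $\Box$

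\section{Appendices}

\subsection{Appendix 1: Proof of Lemma~\ref{lem:ab}}

The idea of replacing $\Phi$ by the solution of a covariant elliptic
equation goes back at least to Groisser \cite{gr}.

Let $\vartheta$ be smooth, with $\vartheta(t)=t$ on $[0,2]$,
$0\le\vartheta'\le1$ and $\vartheta\le3$. The field
$\Phi^\flat:=\vartheta(|\Phi|)\hat\Phi$ is smooth, and satisfies
$|D\Phi^\flat|\le|D\Phi|$ and $||\Phi^\flat|-1|\le|s|$. By the Lax-Milgram
theorem there is $\xi$, with $\xi,D\xi\in L^2$, such that
$\Psi:=\Phi^\flat-\xi$ is a weak solution of
\[
 -D_iD_i\Psi=\xi .
\]
By elliptic regularity $\Psi$ is smooth. Testing with $\xi$ gives
$\|\xi\|_2\le C$. Testing with $(|\Psi|-3)_+\Psi/|\Psi|$ gives
$|\Psi|\le3$. Testing with $\exp(-|x-y|/2)\,\xi$ gives
\begin{equation}\label{eq:xi}
 \int_{\cB(y,2)}(|\xi|^2+|D\xi|^2+|D\Psi|^2)\le C\be(y).
\end{equation}

Let $\zeta:=\chi(\cdot-y)$. Integrate by parts twice in
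$\int\zeta^2|D_iD_j\Psi|^2$, using $D_iD_j-D_jD_i=[F_{ij},\cdot]$ and
$|\Psi|\le3$. We get
\[
 \int\zeta^2|D^2\Psi|^2\le C\int_{\cB(y,2)}(|\xi|^2+|F|^2+|D\Psi|^2)
 +C\int\zeta^2|F||D\Psi|^2 .
\]
By the Kato and Sobolev inequalities, the last term is at most
\[
 C\be(y)^{1/2}\|\zeta D\Psi\|_4^2
 \le C\be(y)^{1/2}\Big(\int\zeta^2|D^2\Psi|^2+\be(y)\Big).
\]
For $y\in G$ and $\eta_0$ small, it can be absorbed. Thus
\begin{equation}\label{eq:L6}
 \|D\Psi\|_{L^6(\cB(y,1))}+\|\xi\|_{L^6(\cB(y,1))}\le C\be(y)^{1/2}.
\end{equation}
By Morrey's inequality, the oscillation of $|\Psi|$ on $\cB(y,1)$ is at
most $C\be(y)^{1/2}$.

To control the mean of $|\Psi|$, note that $s\in L^6$ and
$\nabla s\in L^2$. Hence
$|s(x)|\le\frac1{4\pi}\int|\nabla s(x')|\,|x-x'|^{-2}dx'$. By the
Cauchy-Schwarz inequality,
\[
 \int_{\cB(y,1)}|s|\le C\int\frac{|\nabla s(x)|\,dx}{(1+|x-y|)^2}
 \le Cm(y)^{1/2}.
\]
Since $||\Psi|-1|\le|s|+|\xi|$, we conclude that $|\Psi|\ge\frac12$ on
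$\cB(y,1)$, if $y\in G$ and $\eta_0$ is small.

Set $\phi:=\Psi/|\Psi|$. Then $|D\phi|\le2|D\Psi|$ and
$|\hat\Phi-\phi|\le2|\xi|/|\Psi|$, which gives (\ref{eq:phi}). Finally,
(\ref{eq:k}) follows from (\ref{eq:xi}), (\ref{eq:L6}), the bound
$\|\Phi\|_{L^6(\cB(y,1))}\le C$ and H\"older's inequality. $\Box$

\subsection{Appendix 2: Smoothing, and the bound on the mass}

Suppose a pair is smooth outside a compact set $K$, with $A$ and $\Phi$
locally bounded and $\curl A,\nabla\Phi\in L^2_{loc}$. Mollify it, and use
a cutoff to keep the original pair outside a neighbourhood of $K$. Then
$A$ and $\Phi$ converge in $L^4_{loc}$, while $\curl A$ and $\nabla\Phi$
converge in $L^2_{loc}$. So the energies converge. The total charge is a
flux at infinity, and is unchanged.

Apply this to the pair $\Phi=\phi=-x/|x|$, $A=-\zeta[\phi,\nabla\phi]$,
with $\zeta=1-\exp(-|x|)$. It has charge one and $V=0$. By
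(\ref{eq:curv}), its energy is
\[
 4\pi\int_0^\infty\Big(2\exp(-2t)+\frac{(1-\exp(-2t))^2}{2t^2}\Big)\,dt
 =4\pi(1+2\log2)<12\pi .
\]
This proves the upper bound in (\ref{eq:Mbound}) for all $\lam\ge0$.
$\Box$

\end{document}
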